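# Nori's fundamental group scheme determines the curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth projective curve of genus at least $2$ over an algebraically closed field of characteristic $p>0$. We reconstruct $X$ from its Nori fundamental group scheme. More precisely, every isomorphism between two such group schemes comes, up to conjugation, from a unique isomorphism of curves. The curve is also determined by its $S$-fundamental group scheme and, if it is not ordinary, by its unipotent fundamental group scheme. Finally, Nori's base change conjecture fails for every curve of genus at least $2$.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. A *curve* is smooth, connected and projective over $k$. We write $F$ for the absolute Frobenius and $\omega$ for the canonical bundle. Nori's fundamental group scheme $\pi^N(X,x)$ is the Tannaka group of the category of essentially finite bundles on $X$ [N1, N2].

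### Previous results

Nori conjectured that $\pi^N$, like the étale fundamental group, commutes with extension of algebraically closed fields. Mehta and Subramanian [MS] disproved this for a cuspidal curve. Pauly [P] gave smooth counterexamples, namely certain ordinary curves of genus $2$ in characteristic $2$. Stäbler [St] gave examples in every characteristic. All of these are special curves; see [LT] for a recent account.

Behind the conjecture lies the question of how much of the geometry of $X$ is recorded in $\pi^N(X,x)$. Over number fields and $p$-adic fields, the étale fundamental group with its Galois action determines a hyperbolic curve. This is Grothendieck's anabelian conjecture, proved by Tamagawa and Mochizuki (see [Mo]). For projective curves over $k$ there is no Galois action, and the best general results I know concern quotients of $\pi^N$.

* Over $\overline{\mathbb F}_p$, the étale fundamental group determines a curve of genus $\ge2$ up to finitely many possibilities. This is due to Tamagawa [T], after Raynaud and Pop–Saïdi.
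* The étale fundamental group is not constant in a non-isotrivial family (Saïdi–Tamagawa [ST]).
* The maximal linearly reductive quotient of $\pi^N$ determines the genus and the $p$-rank, and is not constant on the moduli space (Otabe [O]).

### New results

We prove the isomorphism form of the anabelian conjecture for $\pi^N$, over every algebraically closed field of positive characteristic.

**Theorem A.** *Let $X_1,X_2$ be curves of genus $\ge2$, and let $\Pi_i=\pi^N(X_i,x_i)$. The natural map*
$$\operatorname{Isom}_k(X_1,X_2)\longrightarrow \operatorname{Isom}_{k\text{-groups}}(\Pi_1,\Pi_2)\big/\text{conjugation by }\Pi_2(k)$$
*is bijective. In particular, for a curve $X$ of genus $\ge 2$, the $k$-group scheme $\pi^N(X,x)$ determines $X$, and its outer automorphism group is $\operatorname{Aut}_k(X)$.*

This follows from case (a) of the next theorem.

**Theorem B.** *Let $X_1,X_2$ be curves of genus $\ge 2$. Let $\mathcal C(X_i)$ be one of the following categories:*

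* *(a) essentially finite bundles;*
* *(b) strongly semistable bundles of degree $0$;*
* *(c) unipotent bundles, if both curves are non-ordinary;*
* *(d) bundles trivialized by a power of $F$, if both curves have $p$-rank $0$.*

*For every $k$-linear tensor equivalence $\Phi:\mathcal C(X_2)\to\mathcal C(X_1)$ there is a unique pair consisting of a $k$-isomorphism $f:X_1\to X_2$ and a tensor isomorphism $\Phi\cong f^*$.*

The Tannaka groups in (b), (c) and (d) are the $S$-fundamental [BPS, L], unipotent [N2] and local [MS] fundamental group schemes. Each therefore determines the curve under the stated hypothesis. The hypothesis in (c) is necessary, since for an ordinary curve of genus $g$ the unipotent group is the free pro-$p$ group of rank $g$.

We also settle the base change problem for all curves.

**Theorem C.** *Let $X$ be a curve of genus $g$, and let $K\supsetneq k$ be algebraically closed. The homomorphism $\pi^N(X_K,x)\to\pi^N(X,x)_K$ is an isomorphism if and only if $g\le1$.*

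The proofs depend on the infinitesimal part of $\pi^N$. They do not decide whether the étale fundamental group alone determines a curve over $\overline{\mathbb F}_p$ as a scheme.

### The method

Let $\Pi$ be an affine $k$-group scheme. Call a right fpqc $\Pi$-torsor $q:P\to X$ over a curve **admissible** if:

* **(A1)** $H^0(P,\mathcal O_P)=k$ and $H^1(P,\mathcal O_P)=0$;
* **(A2)** the map $a\mapsto a^p$ on $\mathcal O(\Pi)$ is surjective but not injective.

**Theorem D.** *Let $P_1\to X_1$ and $P_2\to X_2$ be admissible torsors under the same group scheme $\Pi$, over curves of genus $\ge2$. Then there is exactly one $\Pi$-equivariant $k$-isomorphism $P_1\to P_2$.*

Here is the idea. Put $\omega_P=q^*\omega$ and
$$S=\bigoplus_{n\ge0}S_n,\qquad S_n=H^0(P,\omega_P^n).$$
By (A1), the ring $S$ is quadratic, and Serre duality expresses $S_1$ through the cohomology of $\Pi$. The Frobenius of $\Pi$ determines the Cartier operator. Locally the Cartier operator is a derivative of order $p-1$, so by the Leibniz rule it detects products of differential forms. This recovers the quadratic relations of $S$, and hence $P=\operatorname{Proj}S$ and $X=P/\Pi$.

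Recovering a curve from the quadrics containing its canonical model is the classical strategy of variational Torelli theorems. Here it is applied to the non-reduced, non-noetherian scheme $P$.

Sections 2–4 prove Theorem D. Section 5 deduces Theorems A and B, and Section 6 proves Theorem C.

## 2. Objects attached to the group scheme

In Sections 2–4, $q:P\to X$ is an admissible $\Pi$-torsor and $X$ has genus $\ge2$. Representations of $\Pi$ are comodules, possibly of infinite dimension.

### 2.1. Definitions that involve only $\Pi$

Let $V^{(1)}=V\otimes_{k,F}k$ be the Frobenius twist of a representation $V$. Twisting extensions gives a $p$-linear map $F:H^1(\Pi,V)\to H^1(\Pi,V^{(1)})$. For $V$ of finite dimension put
$$\Omega(V)=H^1(\Pi,V^\vee)^\vee,$$
and define a $p^{-1}$-linear map $C:\Omega(V^{(1)})\to\Omega(V)$ by
$$\langle C\eta,\xi\rangle^p=\langle\eta,F\xi\rangle .$$
Extend the covariant functor $\Omega$ and the maps $C$ to all representations by direct limits.

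Let $A=\mathcal O(\Pi)$, with $\Pi$ acting by left translation. Let $B=A^{(1)}=\mathcal O(\Pi^{(p)})$, and let
$$\rho:B\to A,\qquad a\otimes\lambda\mapsto\lambda a^p$$
be the comorphism of the Frobenius homomorphism $\Pi\to\Pi^{(p)}$. It is equivariant. By (A2) it is surjective and not injective. Put
$$J=\ker\rho,\qquad \mathfrak m=J^\Pi,\qquad D=\Omega(A).$$
Then $B^\Pi=k\oplus\mathfrak m$. Multiplication by an element of $B^\Pi$ is an endomorphism of the representation $B$, so $\Omega(B)$ is a $B^\Pi$-module.

Right translation on $A$ commutes with left translation, and so makes $D$ a representation of $\Pi$. Explicitly, the coaction $D\to D\otimes A$ is obtained by applying $\Omega$ to the comultiplication of $A$.

**Lemma 2.1.** *We have $J=\mathfrak mB$. In particular $\mathfrak m\ne0$.*

*Proof.* Let $G$ be a quotient of $\Pi$ of finite type, and let $H\subset G^{(p)}$ be the scheme-theoretic image of Frobenius. The ideal of $H$ is $J\cap\mathcal O(G^{(p)})$.

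The subgroup $H$ has the same underlying space as $G^{(p)}$. So $H\backslash G^{(p)}$ is a $k$-scheme of finite type with one point, and is affine. The fibre of $G^{(p)}$ over its $k$-point is $H$. Hence the ideal of $H$ is generated by functions invariant under left translation by $H$. These lie in $\mathfrak m$. Now take the union over all $G$. ∎

### 2.2. Their geometric meaning

Write $V_P$ for the quasi-coherent sheaf on $X$ associated with a representation $V$. The functor $V\mapsto V_P$ is exact and commutes with tensor products and direct limits. There are canonical isomorphisms
$$A_P=q_*\mathcal O_P,\qquad (V^{(1)})_P=F^*V_P,\qquad q^*V_P=V\otimes_k\mathcal O_P .$$

**Lemma 2.2.** *The natural maps $H^i(\Pi,V)\to H^i(X,V_P)$ are bijective for $i=0,1$.*

*Proof.* By (A1) this holds for direct sums of copies of $A$, and for these both groups $H^1$ vanish. Every representation embeds in such a sum. Left exactness gives the case $i=0$. The long exact sequence then gives the case $i=1$. ∎

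In degree $1$, the map sends an extension of representations to the associated extension of sheaves. It therefore commutes with Frobenius. Serre duality now gives, naturally in $V$,
$$\Omega(V)=H^0(X,V_P\otimes\omega).\tag{2.1}$$
Under (2.1), $C$ becomes the Cartier operator
$$H^0(F^*V_P\otimes\omega)=H^0(V_P\otimes F_*\omega)\longrightarrow H^0(V_P\otimes\omega).$$
This is the usual duality between Frobenius and the Cartier operator [Se], and follows from $\operatorname{Res}(C\alpha)^p=\operatorname{Res}\alpha$. Also, (2.1) identifies $D$ with $S_1$, compatibly with the actions of $\Pi$.

## 3. The Cartier operator on an admissible torsor

Put
$$\mathcal A=A_P,\qquad \mathcal B=B_P=\mathcal A\otimes_{\mathcal O_X,F}\mathcal O_X,\qquad \mathcal J=J_P .$$
We write $\mathcal B\omega$ for $\mathcal B\otimes_{\mathcal O_X}\omega$, and similarly for ideals of $\mathcal B$. Powers of ideals are ordinary powers, so $\mathcal J^n=(J^n)_P$. By Lemmas 2.1 and 2.2,
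$$H^0(\mathcal B)=k\oplus\mathfrak m,\qquad H^0(\mathcal J)=\mathfrak m,\qquad \mathcal J=\mathfrak m\mathcal B.$$

We use the following maps:
$$\begin{aligned}
\iota&:\mathcal A\to\mathcal B, & a&\mapsto a\otimes1,\\
\rho&:\mathcal B\to\mathcal A, & a\otimes h&\mapsto a^ph,\\
\nabla&:\mathcal B\to\mathcal B\omega, & a\otimes h&\mapsto a\otimes dh,\\
C&:\mathcal B\omega\to\mathcal A\otimes\omega, & a\otimes\alpha&\mapsto a\otimes C\alpha .
\end{aligned}$$
The map $\rho$ is induced by $\rho:B\to A$, so it is surjective with kernel $\mathcal J$. Both $\rho\iota$ and $\iota\rho$ are $p$-th power maps. We also write $\rho$ for $\rho\otimes\mathrm{id}_\omega$, and we set
$$\delta=\rho\circ\nabla:\mathcal B\to\mathcal A\otimes\omega .$$

Through $\iota$, all these sheaves are quasi-coherent $\mathcal A$-modules. We regard them as sheaves on $P$, which does not change their cohomology. Thus $\mathcal A=\mathcal O_P$, and $\mathcal B=q^*F_*\mathcal O_X$ is locally free of rank $p$ over $\mathcal A$. The maps $\nabla$ and $C$ are $\mathcal A$-linear, and $C\nabla=0$. The maps $\rho$ and $\delta$ are semilinear for the Frobenius of $\mathcal A$.

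Since $P$ is affine over a curve, $H^2$ vanishes on quasi-coherent sheaves. This gives a principle that we use repeatedly:

> **(∗)** A quasi-coherent quotient of a direct sum of quasi-coherent sheaves with $H^1=0$ has $H^1=0$.

**Lemma 3.1.** *The $\mathcal A$-module $\mathcal B$ is generated by its global sections, and $H^1(\mathcal J^n)=0$ for all $n\ge0$.*

*Proof.* Choose $0\ne f\in\mathfrak m$. It is not a section of $\iota(\mathcal A)$, because $H^0(\mathcal A)=k$. It lies in $H^0(X,E\otimes F_*\mathcal O_X)$, where $E=V_P$ for some subrepresentation $V\subset A$ of finite dimension. So $f$ defines a map $E^\vee\to F_*\mathcal O_X$ whose image is not contained in $\mathcal O_X$.

The sheaf $F_*\mathcal O_X/\mathcal O_X$ is torsion-free, and the generic fibre of $F_*\mathcal O_X$ is a field of prime degree $p$ over $k(X)$. Hence multiplication gives a generically surjective map
$$W=\bigoplus_{i=0}^{p-1}(E^\vee)^{\otimes i}\longrightarrow F_*\mathcal O_X .$$
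Let $\mathcal N\subset\mathcal B$ be the image of the free module $q^*W$. It is globally generated, and $H^1(\mathcal N)=0$ by (A1) and (∗).

The quotient $\mathcal B/\mathcal N$ is a sheaf on the preimage of a finite subscheme of $X$, and this preimage is affine. So $\mathcal B/\mathcal N$ is also globally generated with $H^1=0$. Its sections lift to $\mathcal B$. Hence $\mathcal B$ is globally generated and $H^1(\mathcal B)=0$.

Finally, $\mathcal J^n=\mathfrak m^n\mathcal B$ is a quotient of a direct sum of copies of $\mathcal B$, so (∗) applies. ∎

**Local coordinates.** Fix $y\in P$. Choose $t\in\mathcal O_{X,q(y)}$ such that $dt$ generates $\omega$, and write $\nabla b=(\partial b)\,dt$. Then $\partial$ is an $\mathcal A_y$-linear derivation of $\mathcal B_y$. The ring $\mathcal B_y$ is local, since its $p$-th powers lie in $\mathcal A_y$.

We have $\partial(1\otimes t)=1$, and $k\oplus\mathfrak m$ generates $\mathcal B_y$ over $\mathcal A_y$. So there is $\varepsilon\in\mathfrak m$ such that $\partial\varepsilon$ is a unit at $y$. In particular:
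$$\text{for every }y\in P\text{ there is }\varepsilon\in\mathfrak m\text{ such that }\delta\varepsilon\text{ generates }\omega_P\text{ at }y.\tag{3.1}$$

The derivation $(\partial\varepsilon)^{-1}\partial$ sends $\varepsilon$ to $1$. Applying it repeatedly shows that $1,\varepsilon,\dots,\varepsilon^{p-1}$ are linearly independent in $\mathcal B_y\otimes_{\mathcal A_y}\kappa(y)$. They therefore form a basis of $\mathcal B_y$ over $\mathcal A_y$. Since $\varepsilon^p=\iota\rho(\varepsilon)=0$, we obtain
$$\mathcal B_y=\mathcal A_y[\varepsilon]/(\varepsilon^p),\qquad
\rho\Big(\sum a_i\varepsilon^i\Big)=a_0^p,\qquad
\delta\Big(\sum a_i\varepsilon^i\Big)=a_1^p\,\delta\varepsilon.\tag{3.2}$$
Let $\mathcal I\subset\mathcal A$ be the ideal of sections whose $p$-th power is zero. Then $\mathcal J_y=(\mathcal I_y,\varepsilon)$, and so
$$\mathcal J_y^n=\bigoplus_{i=0}^{p-1}\mathcal I_y^{\,n-i}\varepsilon^i,\qquad\text{where }\mathcal I^j=\mathcal A\text{ for }j\le0.\tag{3.3}$$

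**Proposition 3.2.** *The $k$-linear maps $\delta:\mathfrak m\to D$ and $\rho:\Omega(B)\to D$ are surjective.*

*Proof.* Since $\rho:\mathcal B\to\mathcal A$ is surjective, (3.2) shows that the $p$-th power map of the sheaf $\mathcal A$ is surjective. Consider the exact sequence
$$0\to\mathcal I\to\mathcal A\xrightarrow{\,a\mapsto a^p\,}\mathcal A\to0 .$$
As $H^0(\mathcal A)=k$ is perfect and $H^1(\mathcal A)=0$, we get $H^1(\mathcal I)=0$. By Lemma 3.1, $\mathcal I\mathcal B$ is a quotient of a direct sum of copies of $\mathcal I$, and $H^1(\mathcal J^2)=0$. So (∗) gives $H^1(\mathcal I\mathcal B+\mathcal J^2)=0$.

By (3.2) and (3.3), the sequence
$$0\to\mathcal I\mathcal B+\mathcal J^2\to\mathcal J\xrightarrow{\ \delta\ }\omega_P\to0$$
is exact. Taking sections proves the first assertion. The second follows because $\delta f=\rho(\nabla f)$. ∎

**Lemma 3.3.** *For $f_1,\dots,f_{p-1}\in\mathfrak m$ and $\eta\in\Omega(B)$, the following identity holds in $S_p$:*
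$$\big(C(f_1\cdots f_{p-1}\eta)\big)^p=\delta f_1\cdots\delta f_{p-1}\cdot\rho(\eta).$$

*Proof.* On $X$ we have $C(h\,dt)=c\,dt$ with $c^p=-\partial^{p-1}h$. Checking on sections $a\otimes h$, we deduce that every local section $b$ of $\mathcal B$ satisfies
$$\big(C(b\,dt)\big)^p=-\rho(\partial^{p-1}b)\,(dt)^p .$$
Write $\eta=b_0\,dt$ and take $b=f_1\cdots f_{p-1}b_0$. Expand $\partial^{p-1}b$ by the Leibniz rule. The map $\rho$ kills every term in which some $f_i$ is not differentiated. The remaining terms add up to $(p-1)!\,\partial f_1\cdots\partial f_{p-1}\,b_0$, and $(p-1)!=-1$ in $k$. ∎

**Proposition 3.4.** *An element $\alpha\in D$ satisfies $\alpha^p=0$ in $S_p$ if and only if $\alpha\in C(\Omega(J^p))$.*

*Proof.* The elements with $\alpha^p=0$ are the sections of $\mathcal I\omega_P$. We claim that the sequence
$$\mathcal J^{p+1}\xrightarrow{\ \nabla\ }\mathcal J^p\omega\xrightarrow{\ C\ }\mathcal I\omega_P\to0\tag{3.4}$$
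is defined and exact.

Work at $y$, with $\varepsilon$ as above. By (3.3),
$$(\mathcal J^p\omega)_y=\bigoplus_{i=0}^{p-1}\mathcal I_y^{\,p-i}\,\varepsilon^i\nabla\varepsilon .$$
For $i\le p-2$, the form $\varepsilon^i\nabla\varepsilon=\nabla(\varepsilon^{i+1})/(i+1)$ is killed by $C$. The form $C(\varepsilon^{p-1}\nabla\varepsilon)$ generates $\omega_P$ at $y$, because its $p$-th power is $(\delta\varepsilon)^p$ by Lemma 3.3. So $C$ maps $(\mathcal J^p\omega)_y$ onto $(\mathcal I\omega_P)_y$, with kernel
$$\bigoplus_{i=0}^{p-2}\mathcal I_y^{\,p-i}\varepsilon^i\nabla\varepsilon
=\nabla\Big(\bigoplus_{j=0}^{p-1}\mathcal I_y^{\,p+1-j}\varepsilon^j\Big)=\nabla(\mathcal J_y^{p+1}).$$
This proves the claim.

By Lemma 3.1 and (∗), $H^1(\nabla\mathcal J^{p+1})=0$. Hence $C$ maps $H^0(\mathcal J^p\omega)=\Omega(J^p)$ onto $H^0(\mathcal I\omega_P)$. ∎

## 4. Reconstruction

**Proposition 4.1.** *The subspace*
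$$N=\ker\big(\mathfrak m\otimes D\to S_2,\quad f\otimes\alpha\mapsto\delta f\cdot\alpha\big)$$
*of $\mathfrak m\otimes D$ depends only on $\Pi$, and not on $X$ or $P$.*

*Proof.* By Proposition 3.2, every element of $\mathfrak m\otimes D$ can be written as $z=\sum f_i\otimes\rho(\eta_i)$ with $\eta_i\in\Omega(B)$. Let $s\in S_2$ be its image. For $\varepsilon\in\mathfrak m$, Lemma 3.3 gives
$$\Big(C\big(\varepsilon^{p-2}\textstyle\sum f_i\eta_i\big)\Big)^p=(\delta\varepsilon)^{p-2}s .$$
When $p=2$, the factors with exponent $p-2$ are equal to $1$.

By (3.1), $s=0$ if and only if the right side vanishes for all $\varepsilon$. By Proposition 3.4, it follows that
$$z\in N\iff C\big(\varepsilon^{p-2}\textstyle\sum f_i\eta_i\big)\in C(\Omega(J^p))\ \text{ for all }\varepsilon\in\mathfrak m .$$
Everything on the right was defined in §2.1 in terms of $\Pi$. ∎

Let $R\subset D\otimes D$ be the kernel of the multiplication $D\otimes D\to S_2$. Let $T(D)$ be the tensor algebra of $D$.

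**Proposition 4.2.** *We have $S=T(D)/(R)$, and the canonical map $P\to\operatorname{Proj}S$ is an isomorphism.*

*Proof.* We use the base-point-free pencil trick. Choose $u,v\in H^0(X,\omega)$ with no common zero. For $n\ge2$ the bundle $\omega^{n-2}$ is globally generated, so $H^1(\omega_P^{n-2})=0$ by (A1) and (∗). The Koszul sequence of $u,v$ therefore gives exact sequences
$$0\to S_{n-2}\xrightarrow{(v,-u)}S_{n-1}^{\oplus2}\xrightarrow{(u,v)}S_n\to0\qquad(n\ge2).\tag{4.1}$$

Let $Q=T(D)/(R)$, which is commutative. The map $Q_n\to S_n$ is bijective for $n\le2$. In particular $Q_2=uQ_1+vQ_1$, and so $Q_n=uQ_{n-1}+vQ_{n-1}$ for all $n\ge2$. For $n\ge 3$, consider
$$Q_{n-1}^{\oplus2}\big/(v,-u)Q_{n-2}\longrightarrow Q_n\longrightarrow S_n .$$
The first map is surjective. The composite is bijective by induction and (4.1). Hence $Q_n=S_n$.

Since the genus is at least $2$, the open sets $\{u\ne0\}$ and $\{v\ne0\}$ of $X$ are affine. Their preimages cover $P$ and are affine, with coordinate rings $S[u^{-1}]_0$ and $S[v^{-1}]_0$. By (4.1), the corresponding two charts cover $\operatorname{Proj}S$. ∎

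**Proof of Theorem D.**

*Existence.* The two torsors have the same $\mathfrak m$, the same representation $D$, and, by Proposition 4.1, the same subspace $N$. They give surjections $\delta_1,\delta_2:\mathfrak m\to D$ and spaces of relations $R_1,R_2\subset D\otimes D$. Surjectivity implies
$$R_i=(\delta_i\otimes\mathrm{id})(N).$$

Let $f,h\in\mathfrak m$. Computing on $P_2$ shows that $f\otimes\delta_2h-h\otimes\delta_2f\in N$. On $P_1$, this says that
$$\delta_1f\cdot\delta_2h=\delta_1h\cdot\delta_2f\quad\text{in }H^0(P_1,\omega_{P_1}^2).$$
Consider the function $\delta_2h/\delta_1h$ on the open subset of $P_1$ where $\delta_1h$ generates $\omega_{P_1}$. By (3.1) these open sets cover $P_1$, and by the last identity the functions agree on overlaps. They define an element $c\in H^0(P_1,\mathcal O)=k$ with $\delta_2=c\,\delta_1$. Since $\delta_2\ne0$, we have $c\ne0$. Hence $R_1=R_2$.

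By Proposition 4.2, the identity of $D$ extends to an isomorphism between the graded rings $S$ of $P_1$ and $P_2$. It is $\Pi$-equivariant, because it is so on the generators. Taking $\operatorname{Proj}$ gives an equivariant isomorphism $P_1\to P_2$.

*Uniqueness.* Let $\sigma$ be an equivariant $k$-automorphism of an admissible torsor $P$. It descends to an automorphism of $X$, and acts by pull-back on $H^1(X,V_P^\vee)$ and $H^0(X,V_P\otimes\omega)$ for every $V$ of finite dimension.

The first action is trivial, since by Lemma 2.2 every class comes from an extension of representations. The Serre pairing is invariant under $\sigma$, so the second action is trivial too. Passing to the limit over $V\subset A$, we see that $\sigma$ acts trivially on $S_1$. By Proposition 4.2 it acts trivially on $S$, and so $\sigma=\mathrm{id}$. ∎

## 5. Proofs of Theorems A and B

To verify (A2) we use a singular curve lying over $X$. Let $\nu:X'\to X$ be the morphism $F$, with the $k$-structure of the source changed so that $\nu$ is a $k$-morphism.

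Let $X$ have genus $g\ge2$. If $X$ is not ordinary, then
$$H^1(X,\alpha_p)=\ker\big(F\mid H^1(\mathcal O_X)\big)\ne0,$$
and we put $G=\alpha_p$. If $X$ is ordinary, then $H^1(X,\mu_p)=\operatorname{Pic}(X)[p]\neq0$, and we put $G=\mu_p$. Fix a nontrivial $G$-torsor $\tau:Y\to X$.

**Lemma 5.1.**

1. *The scheme $Y$ is integral, and $\nu=\tau\circ n$, where $n:X'\to Y$ is the normalization.*
2. *For every vector bundle $M$ on $Y$, the bundle $\nu^*\tau_*M$ has a filtration with $p$ graded pieces, each isomorphic to $n^*M$.*
3. *We have $h^1(\mathcal O_Y)=p(g-1)+1$.*
4. *Every vector bundle $E$ on $X'$ is isomorphic to $n^*M$ for some vector bundle $M$ on $Y$. If $E$ is unipotent, then $M$ can be chosen unipotent.*

*Proof.* (1) Locally $Y$ is given by an equation $z^p=h$. Its Frobenius pull-back $z^p=h^p$ has the unique section $z=h$. These sections glue and define $n$.

Consider the algebra map $\tau_*\mathcal O_Y\to\nu_*\mathcal O_{X'}$. Its image is not contained in $\mathcal O_X$, because $Y$ has no section. As in Lemma 3.1, the map is therefore generically surjective. Both sheaves are locally free of rank $p$, so it is injective with cokernel of finite length. This proves (1).

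(2) The section $n$ identifies $X'\times_XY$ with $X'\times G$. So $\nu^*\tau_*M$ is the direct image of a vector bundle on $X'\times G$ whose restriction to $X'\times\{1\}$ is $n^*M$. Filter this bundle by the powers of the maximal ideal of $\mathcal O(G)\cong k[z]/(z^p)$.

(3) By (2), $\tau_*\mathcal O_Y$ has degree $0$. Hence $\chi(\mathcal O_Y)=p(1-g)$.

(4) The map $n$ is a homeomorphism, and is an isomorphism outside a finite set. Trivialize $E$ on an open neighbourhood of this set. Then glue the trivial bundle on the corresponding open subset of $Y$ to $E$ on the smooth locus.

For unipotent $E$, lift the successive extensions by $\mathcal O$ one at a time. This is possible because $H^1(Y,M')\to H^1(X',n^*M')$ is surjective for every vector bundle $M'$ on $Y$, the sheaf $n_*\mathcal O_{X'}/\mathcal O_Y$ having finite support. ∎

Each category $\mathcal C(X)$ in Theorem B is a full abelian subcategory of the coherent sheaves, closed under tensor products and duals. It is Tannakian with fibre functor $x^*$ [N1, N2, BPS, L, MS].

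We also use the theorem of Biswas and dos Santos [BdS]: *a vector bundle on a smooth projective variety over $k$ is essentially finite if and only if it becomes trivial after pull-back by a proper surjective morphism.* Over a curve, one can take this morphism to be a finite cover by a curve.

**Lemma 5.2.** *In each case of Theorem B, $\mathcal C(X)$ is closed under extensions. In cases (a), (b) and (d), $F^*E\in\mathcal C(X)$ implies $E\in\mathcal C(X)$.*

*Proof.* The second assertion follows from the definitions and [BdS]. The first is clear in cases (b) and (c). In case (d) it holds because $F$ is nilpotent on $H^1(\mathcal O_X)$.

In case (a), pass to a finite cover on which both ends of the extension are trivial. The extension class is then a matrix with entries in $H^1(\mathcal O)$. This space is spanned by classes killed by a power of $F$ and classes fixed by $F$. The latter die on étale $\mathbb Z/p$-covers. So the extension becomes trivial on a further finite cover. ∎

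**Lemma 5.3.** *In each case of Theorem B, the Tannaka group $\Pi$ of $(\mathcal C(X),x^*)$ satisfies (A2).*

*Proof.* The bundles associated with the $G$-torsor $Y$ belong to $\mathcal C(X)$. Indeed, for $\mu_p$ they are sums of $p$-torsion line bundles, and for $\alpha_p$ they are unipotent. So $Y$ is induced by a nontrivial homomorphism $\Pi\to G$. This is faithfully flat because $G$ has order $p$. Thus $\mathcal O(G)\subset\mathcal O(\Pi)$, and the $p$-th power map of $\mathcal O(\Pi)$ is not injective.

For surjectivity, let $E\in\mathcal C(X)$, and identify $X'$ with $X$ as a scheme. Choose $M$ as in Lemma 5.1(4), and put $W=\tau_*M$. By Lemma 5.1(2), $F^*W$ is an iterated extension of copies of $E$.

In cases (a), (b) and (d), Lemma 5.2 gives $W\in\mathcal C(X)$. In case (c) we choose $M$ unipotent. Then $W$ is an iterated extension of copies of the unipotent bundle $\tau_*\mathcal O_Y$, so again $W\in\mathcal C(X)$.

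Since $E$ is a quotient of $F^*W$, every finite-dimensional representation of $\Pi$ is a quotient of a Frobenius twist. As $k$ is perfect, its matrix coefficients are $p$-th powers. Every element of $\mathcal O(\Pi)$ is a matrix coefficient, so surjectivity follows. ∎

**Proof of Theorem B.** Let $\Pi$ be the Tannaka group of $(\mathcal C(X_2),x_2^*)$. Exact $k$-linear tensor functors from finite-dimensional representations of $\Pi$ to vector bundles correspond to $\Pi$-torsors [N1, §2]. So the equivalences
$$\operatorname{Rep}\Pi\xrightarrow{\ \sim\ }\mathcal C(X_2)\xrightarrow{\ \Phi\ }\mathcal C(X_1)$$
define $\Pi$-torsors $P_2\to X_2$ and $P_1\to X_1$.

Each functor $V\mapsto V_{P_j}$ is fully faithful, and its essential image is closed under extensions by Lemma 5.2. Hence $H^i(\Pi,V)=H^i(X_j,V_{P_j})$ for $i=0,1$. Passing to the limit over $V\subset\mathcal O(\Pi)$ gives (A1). Lemma 5.3 gives (A2).

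By Theorem D there is a unique equivariant isomorphism $P_1\to P_2$. Such an isomorphism is the same as an isomorphism $f:X_1\to X_2$ together with an isomorphism of torsors $P_1\cong f^*P_2$. The latter is the same as a tensor isomorphism $\Phi\cong f^*$. ∎

**Proof of Theorem A.** Let $f:X_1\to X_2$ be an isomorphism. The fibre of the universal $\Pi_2$-torsor over $f(x_1)$ has a $k$-point, since its set of $k$-points is an inverse limit of nonempty finite sets. The choice of such a point identifies $f^*$ with restriction along an isomorphism $\Pi_1\to\Pi_2$. This defines the map in the theorem.

Every isomorphism $\Pi_1\to\Pi_2$ induces a tensor equivalence between the categories of essentially finite bundles. Two isomorphisms induce isomorphic tensor functors exactly when they are conjugate under $\Pi_2(k)$. So bijectivity follows from Theorem B(a). ∎

**Corollary 5.4.** *Let $X_1,X_2$ be smooth, projective, geometrically connected curves of genus $\ge2$ over a perfect field $k_0$ of characteristic $p$, with rational points $x_1,x_2$. If $\pi^N(X_1,x_1)\cong\pi^N(X_2,x_2)$ over $k_0$, then $X_1\cong X_2$ over $k_0$.*

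*Proof.* Identify the two group schemes. Nori's group scheme and its universal torsor commute with separable algebraic extensions [N2, Ch. II]. Over $\overline{k_0}$, Theorem D gives an equivariant isomorphism between the universal torsors. By uniqueness it commutes with the Galois action. So the induced isomorphism of curves descends to $k_0$. ∎

## 6. Proof of Theorem C

For $g=0$ the group scheme is trivial. For an elliptic curve it is $\varprojlim X[m]$ by [N3]. Both commute with base change.

Let $g\ge2$, and let $\tau:Y\to X$ be as in Section 5. The idea of using line bundles on a cuspidal curve is due to Mehta and Subramanian [MS]. We transfer these bundles to $X$ by direct image. A general theorem on direct images of essentially finite bundles appears in [ABETZ], but Lemma 5.1 suffices here.

The group scheme $\operatorname{Pic}^0_Y$ is smooth, of dimension $p(g-1)+1$ by Lemma 5.1(3). Therefore
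$$U=\ker\big(n^*:\operatorname{Pic}^0_Y\to\operatorname{Pic}^0_{X'}\big)$$
has dimension at least $(p-1)(g-1)>0$. Choose $L\in U(K)\setminus U(k)$, and put
$$E_L=(\tau_K)_*L .$$
This is a bundle of rank $p$ on $X_K$. By Lemma 5.1(2), applied over $K$, the bundle $\nu_K^*E_L$ is unipotent. By Lemma 5.2, $E_L$ is essentially finite.

Suppose that $\pi^N(X_K,x)\to\pi^N(X,x)_K$ is an isomorphism. Then $E_L$ comes from a representation of $\Gamma_K$, for some finite quotient $\Gamma$ of $\pi^N(X,x)$. We may enlarge $\Gamma$ so that it dominates the quotient $G$. Let $Z\to X$ be the corresponding $\Gamma$-torsor. Then:

* $H^0(Z,\mathcal O_Z)=k$;
* $E_L$ becomes trivial on $Z_K$;
* the induced map $r:Z\to Y$ is a torsor under $H=\ker(\Gamma\to G)$.

The line bundle $r_K^*L$ is a quotient of the trivial bundle $r_K^*\tau_K^*E_L$, so it is globally generated. It has degree $0$ on every irreducible component of $Z_K$. The morphism to projective space that it defines therefore sends the connected scheme $Z_K$ to a single point. Hence $r_K^*L$ is trivial.

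Thus $L$ is given by a descent datum on $\mathcal O_{Z_K}$. Since $H^0(Z_K,\mathcal O)=K$, such a datum is a character of $H_K$. The group scheme $H$ is finite and $k$ is algebraically closed, so every character of $H_K$ is defined over $k$. Hence $L$ is defined over $k$, contrary to its choice. ∎

**Remark 6.1.** If $X$ has $p$-rank $0$, then $E_L$ is trivialized by a power of Frobenius. The same proof then shows that the local fundamental group scheme also fails to commute with base change.

**Remark 6.2.** Let $p=g=2$ and let $X$ be ordinary. After twisting by a line bundle of order $4$, the bundles $E_L$ lie on the line denoted $V^{-1}(A_1)$ in [P, §4]. Pauly shows that this line contains no stable bundle trivialized by $F^2$, and passes to higher iterates of Frobenius. That step leads to his condition on the curve. The condition is unnecessary for $\pi^N$, because a non-split self-extension of a torsion line bundle is still essentially finite.
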